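\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\e}{\varepsilon}
\newcommand{\nn}{\mathbf n}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\title{Problem with critical Sobolev exponent:\\ Betti numbers and the number of positive solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\Omega$ be a smooth bounded domain in $\R^n$, $n\ge3$, and let $q=\frac{2n}{n-2}$. Bahri and Coron proved that the problem $-\Delta u=u^{q-1}$, $u>0$ in $\Omega$, $u=0$ on $\partial\Omega$, has a solution when the $\Z_2$-homology of $\Omega$ is nontrivial. We prove that the number of solutions, counted with multiplicity, is at least the sum of the Betti numbers of $\Omega$ in positive degrees, over any field. No smallness or symmetry is assumed. On a generic domain these solutions are distinct, and they persist for weights close to a constant. The bound is optimal: for every $b$, some ball with $b$ holes carries exactly $b$ solutions.
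\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge3$, be a bounded connected open set of class $C^3$, and let $q=\frac{2n}{n-2}$. Our starting point is the problem
\begin{equation}\label{W}
-\dv(p(x)\nabla u)=u^{q-1}+\lambda u,\quad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega .
\end{equation}
Hadiji and Yazidi \cite{HY} extended to nonconstant weights $p$ the theorem of Brezis and Nirenberg \cite{BN} and, for $\lambda=0$, the theorem of Coron \cite{Co} on domains with a small hole. Behind the second result lies the question of how the shape of $\Omega$ governs the set of solutions. This question is already difficult for
\begin{equation}\label{P}
-\Delta u=u^{q-1},\quad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega .
\end{equation}

Pohozaev's identity excludes solutions of \eqref{P} in starshaped domains. Bahri and Coron \cite{BC} showed that a solution exists if $H_d(\Omega;\Z_2)\ne0$ for some $d\ge1$; see also \cite{Br}. Their proof is by contradiction and gives one solution, however rich the topology is. The same is true of recent extensions such as \cite{RRY}. Several positive solutions are known in domains of special shape, for instance with shrinking holes (Rey \cite{Re}; Li, Yan and Yang \cite{LYY}) or with thin parts removed (Passaseo \cite{Pa}). Symmetries give further solutions which change sign \cite{CF}. For general domains, Benci and Cerami \cite{BeC} bounded the number of positive solutions from below by Betti numbers, but for a subcritical exponent. Their argument rests on functions concentrated at one point, and these disappear in the critical limit. To our knowledge, no lower bound larger than one and depending only on the topology was known for \eqref{P}.

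The solutions of \eqref{P} are the nonzero critical points in $H^1_0(\Omega)$ of
\[
I(u)=\frac12\int_\Omega|\nabla u|^2-\frac1q\int_\Omega u_+^q .
\]
Let $S$ be the best Sobolev constant and $\beta=\frac1nS^{n/2}$. Since $S$ is not attained in $\Omega$, every solution satisfies $I(u)>\beta$. The critical groups of an isolated solution $u$ at level $c$, over a field $\F$, are
\[
C^d(u;\F)=H^d(\{I\le c\},\{I\le c\}\setminus\{u\};\F).
\]
As usual in Morse theory \cite{Ch}, the multiplicity of $u$ is $\sum_d\dim C^d(u;\F)$; we take its supremum over $\F$. It equals $1$ if $u$ is nondegenerate. Let $N(\Omega)$ be the sum of the multiplicities of the solutions of \eqref{P}, with $N(\Omega)=\infty$ if there are infinitely many solutions. Set
\[
b_\F(\Omega)=\sum_{d\ge1}\dim H^d(\Omega;\F),\qquad b(\Omega)=\max_\F b_\F(\Omega).
\]
Our main result is a Morse inequality at the critical exponent.

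\begin{theorem}\label{T1}~\\
1) For every $\Omega$ we have $N(\Omega)\ge b(\Omega)$.\\
2) Suppose that \eqref{P} has finitely many solutions, all nondegenerate. Then for every $d\ge1$, at least $\sum_{j\ge d}\dim H^j(\Omega;\Z_2)$ of them have Morse index $\ge d+2$.\\
3) Let $k\ge1$. If no solution satisfies $I(u)\le k\beta$, then $N(\Omega)\ge\binom{b_{\Z_2}(\Omega)+k-1}{k}$.
\end{theorem}

\begin{corollary}\label{C}
For a residual set of small $\psi\in C^3(\bar\Omega;\R^n)$, problem \eqref{P} has at least $b(\Omega)$ distinct solutions in $(\mathrm{Id}+\psi)(\Omega)$. In each of these domains the same holds for \eqref{W} when $\|p-1\|_\infty+|\lambda|$ is small enough.
\end{corollary}

\begin{remark}~\\
1) For $n=3$, $b(\Omega)$ is the number of cavities plus the total genus of $\partial\Omega$. So each cavity and each handle counts, whatever its size. Their contributions do not cancel, although they do in the Euler characteristic.\\
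2) We say nothing about weights far from a constant, nor about noncontractible domains with $b(\Omega)=0$, which exist for $n\ge4$.
\end{remark}

We keep two ideas of \cite{BC}. A topological class is carried from the level $k\beta$ to the level $(k+1)\beta$ by a transfer and a product, and a superposition of $m$ bubbles has energy below $m\beta$ when $m$ is large. The new point is to run this induction in the presence of solutions, on a whole space of classes at once. We split the cohomology of each energy strip into a part due to concentration and a part due to solutions. We then map the classes into a free graded-commutative algebra, where the inductive step is multiplication by an element which is not a zero divisor. Hence the dimension can drop only at solutions, and by at most their multiplicity. It starts at $b(\Omega)$ and ends at $0$.

The second part of the paper shows that the bound cannot be improved. Here all positive solutions are counted, with no bound on the energy.

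\begin{theorem}\label{T2}
For every $n\ge3$ and $b\ge1$ there is a ball with $b$ spherical holes in which \eqref{P} has exactly $b$ solutions, all nondegenerate.
\end{theorem}

Section 2 collects the analytic and topological tools. Theorem \ref{T1} and Corollary \ref{C} are proved in Section 3, and Theorem \ref{T2} in Section 4.

\section{Some preliminary results}

We write $H=H_0^1(\Omega)$, $\|u\|=\|\nabla u\|_2$ and $\kappa=\frac{n-2}2$. By \cite{CGS}, the positive solutions of $-\Delta U=U^{q-1}$ in $\R^n$ are the bubbles
\[
U_{a,\tau}(x)=(n(n-2))^{\kappa/2}\Big(\frac{\tau}{\tau^2+|x-a|^2}\Big)^{\kappa}.
\]
They satisfy $\int|\nabla U|^2=\int U^q=S^{n/2}$.

Let $E$ be the space of finite signed measures on $\bar\Omega$, with the norm $\sup\{\int\varphi\,d\mu:|\varphi|\le1,\ \mathrm{Lip}\,\varphi\le1\}$. On nonnegative measures this norm gives the weak convergence. Set
\[
\nu(u)=S^{-n/2}u_+^q\,dx,\qquad \Sigma_k=\Big\{\sum_{i=1}^k\delta_{a_i}:a_i\in\bar\Omega\Big\},\qquad d_k(u)=\dist_E(\nu(u),\Sigma_k).
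\]
We fix a compact polyhedron $X\subset\Omega$ whose inclusion in $\bar\Omega$ is a homotopy equivalence.

\medskip\noindent{\bf Test functions.}
Fix $0<\rho<\dist(X,\partial\Omega)$. For $a\in X$ let $\phi_a=(U_{a,\tau}-\gamma_\tau)_+\in H$, where $\gamma_\tau=O(\tau^\kappa)$ is the value of $U_{a,\tau}$ on $\partial B(a,\rho)$. We have $\|\phi_a\|^2\le S^{n/2}$, $\phi_a^q\ge U_{a,\tau}^q-q\gamma_\tau U_{a,\tau}^{q-1}$ and $\int U_{a,\tau}^{q-1}=O(\tau^\kappa)$. Hence, for small $\tau$ and all $s\ge0$,
\begin{equation}\label{one}
I(s\phi_a)\le S^{n/2}\Big(\frac{s^2}2-(1-C\tau^{n-2})\frac{s^q}q\Big)\le\beta+C_0\tau^{n-2}.
\end{equation}
We superpose bubbles by
\begin{equation}\label{f}
f=\Big(\sum_{i=1}^ks_i^2\phi_{a_i}^2\Big)^{1/2},\qquad a_i\in X,\ s_i\ge0 .
\end{equation}
This is a continuous function of the parameters, with values in $H$. For $u,v\ge0$ in $H$ and $w=\sqrt{u^2+v^2}$, a classical computation (see \cite{BBL}) gives
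\begin{equation}\label{sub}
I(u)+I(v)-I(w)=\frac12\int_{\{w>0\}}\frac{|u\nabla v-v\nabla u|^2}{w^2}+\frac1q\int(w^q-u^q-v^q).
\end{equation}
Both integrands are nonnegative.

\begin{lemma}\label{test}~\\
a) There is $m_0$ such that, for $k\ge m_0$ and small $\tau$, the supremum of $I$ over the functions \eqref{f} is less than $k\beta$.\\
b) Let $k\ge1$ and $r>0$. If $\eta$ and $\tau$ are small, then $I(f)>k\beta-3\eta$ implies $\|\nu(f)-\sum_i\delta_{a_i}\|_E<r/2$.
\end{lemma}

\begin{proof}
a) Let $\tau\le d\le\rho/4$, $D=|a-a'|\le d$, $u=s\phi_a$ and $v=s'\phi_{a'}$. We claim that for $s,s'\in[\frac12,2]$ the right side of \eqref{sub} is at least $c(\tau/d)^{n-2}$, where $c=c(n)>0$.

If $D\le\tau$, both functions are comparable to $\tau^{-\kappa}$ on $B(a,\tau)$, so the second integral is at least $c$. If $D>\tau$, consider the ball of radius $D/8$ centered at $\frac{a+a'}2$. There $u$ and $v$ are comparable to $\tau^\kappa D^{2-n}$. Their derivatives in the direction $a'-a$ have opposite signs and size at least $c\tau^\kappa D^{1-n}$. So the first integral is at least $c(\tau/D)^{n-2}$. This proves the claim.

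Fix $d$ with $cd^{2-n}\ge3C_0$. Then
\[
I(\sqrt{u^2+v^2})\le2\beta-C_0\tau^{n-2}.
\]
For small $\tau$ this also holds when $s$ or $s'$ is outside $[\frac12,2]$, by \eqref{one}. Cover $X$ by $J$ sets of diameter at most $d$, and let $m_0=3J+2$. Any $k\ge m_0$ points of $X$ can be grouped into at least $J+1$ pairs at distance at most $d$, and at most $J$ single points. By \eqref{one} and \eqref{sub}, $I(f)\le k\beta-C_0\tau^{n-2}$.

b) By \eqref{sub}, $I(f)\le\sum_iI(s_i\phi_{a_i})-\frac1q\int(f^q-\sum_is_i^q\phi_{a_i}^q)$. So \eqref{one} forces every $s_i$ to be close to $1$, and the nonnegative function $f^q-\sum_is_i^q\phi_{a_i}^q$ to be small in $L^1$. Finally $\nu(\phi_a)\to\delta_a$ uniformly in $a$ as $\tau\to0$.
\end{proof}

\noindent{\bf An approximate problem.}
For Theorem \ref{T1} we may assume that the set $\mathcal S$ of solutions of \eqref{P} is finite, and we do so until that theorem is proved. Fix $L>1$ larger than $\|u\|_\infty$ for all $u\in\mathcal S$. Let $\ell$ be a smooth nondecreasing function with $\ell=0$ on $(-\infty,L]$ and $\ell(s)=\log s$ for large $s$. For small $\e>0$ set
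\[
g_\e(s)=s_+^{q-1}e^{-\e\ell(s)},\qquad G_\e(s)=\int_0^sg_\e,\qquad I_\e(u)=\frac12\|u\|^2-\int_\Omega G_\e(u).
\]
Then $I_\e\ge I$, $I_\e\in C^2(H)$, and
\begin{equation}\label{AR}
0\le qG_\e(s)-sg_\e(s)=\e\int_0^st\ell'(t)g_\e(t)\,dt\le C\e\, G_\e(s).
\end{equation}
Hence bounds on $I_\e(u)$ and $I_\e'(u)$ give a bound on $\|u\|$ which is uniform in $\e$. As $g_\e$ is subcritical, $I_\e$ satisfies the Palais--Smale condition.

Each $u\in\mathcal S$ is an isolated critical point of $I_\e$, with the same critical groups as for $I$. Indeed, the two Hessians at $u$ coincide. The Lyapunov--Schmidt reduction to their kernel can be carried out in $C_0^1(\bar\Omega)$, so it involves only functions smaller than $L$. The two reduced functions therefore coincide, and the shifting theorem \cite[Chapter I]{Ch} applies.

The next lemma is a form of Schoen's observation that positive solutions which blow up have weak limit zero (see \cite{BLR}). The moving spheres argument follows \cite{LZ}.

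\begin{lemma}\label{blow}
Let $\e_j\to0$, and let $u_j$ be critical points of $I_{\e_j}$ with bounded energy and $M_j=\max u_j\to\infty$. Then $u_j\rightharpoonup0$ and $\e_j\log M_j\to0$.
\end{lemma}

\begin{proof}
The function $g_\e(s)/s^{q-1}$ is nonincreasing. So the boundary estimate of de Figueiredo, Lions and Nussbaum \cite{FLN}, obtained by Kelvin transform and moving planes, applies. It gives $C,d_0>0$, depending only on $\Omega$, such that
\begin{equation}\label{bdry}
u_j(x)\le C\|u_j\|_1\quad\text{if }\dist(x,\partial\Omega)\le2d_0 .
\end{equation}
Thus a maximum point $x_j$ lies at distance more than $2d_0$ from $\partial\Omega$.

Let $\mu_j^{-2}=M_j^{q-2-\e_j}$, $R_j=d_0/\mu_j$ and $v_j(y)=u_j(x_j+\mu_jy)/M_j$. Then $-\Delta v_j=h_j(v_j)$, where $h_j(s)=g_{\e_j}(M_js)/g_{\e_j}(M_j)$ tends to $s^{q-1}$ uniformly on $[0,1]$. Hence $v_j\to v=(1+\frac{|y|^2}{n(n-2)})^{-\kappa}$ locally uniformly. We claim that for large $j$
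\begin{equation}\label{min}
\min_{|y|=R_j}v_j\le(n/R_j)^{n-2}.
\end{equation}
Suppose not, along a subsequence. For $0<t\le n$ let $v_j^{(t)}(y)=(t/|y|)^{n-2}v_j(t^2y/|y|^2)$. Since $h_j(s)/s^{q-1}$ is nonincreasing, $-\Delta v_j^{(t)}\le h_j(v_j^{(t)})$ for $|y|\ge t$. Since $v_j\le1$, we have $v_j^{(t)}<v_j$ on $|y|=R_j$. The inequality $v_j^{(t)}\le v_j$ on $t\le|y|\le R_j$ holds for small $t$, because $v_j$ is positive and $|y|^\kappa v_j$ is radially increasing near $0$. By the strong maximum principle and Hopf's lemma, it persists up to $t=n$. Letting $j\to\infty$ and then $|y|\to\infty$, we get $n^{n-2}\le(n(n-2))^\kappa$, which is false.

By \eqref{min} there is $y_j$, at distance at least $d_0$ from $\partial\Omega$, with $u_j(y_j)\le CM_j\mu_j^{n-2}\le CM_j^{-1/2}$. The Green function of $\Omega$ satisfies
\[
\mathcal G(y_j,z)\ge c\dist(z,\partial\Omega)\ge c'\int_\Omega\mathcal G(x,z)\,dx .
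\]
Since $-\Delta u_j\ge0$, it follows that $\|u_j\|_1\le CM_j^{-1/2}$. In particular $u_j\rightharpoonup0$.

By \eqref{bdry} and elliptic estimates, $|\nabla u_j|\le CM_j^{-1/2}$ on $\partial\Omega$. Pohozaev's identity then gives $\int(qG_{\e_j}(u_j)-u_jg_{\e_j}(u_j))\le C/M_j$. By \eqref{AR} the integrand is nonnegative, and $B(x_j,\mu_j)$ contributes at least $c\e_jM_j^{q-\e_j}\mu_j^n\ge c\e_j$. So $\e_j\le C/M_j$.
\end{proof}

We also need a variant of Struwe's compactness theorem \cite{St}.

\begin{lemma}\label{PS}
Let $\e_j\to0$, $I_{\e_j}(u_j)\to c$ and $I'_{\e_j}(u_j)\to0$. Along a subsequence $u_j\rightharpoonup u_0\in\mathcal S\cup\{0\}$, and there are $l\ge0$, $x_i\in\bar\Omega$ and $\alpha_i\ge1$ such that
\[
c=I(u_0)+\beta\sum_{i=1}^l\alpha_i^2,\qquad \nu(u_j)\to\nu(u_0)+\sum_{i=1}^l\alpha_i^q\delta_{x_i}.
\]
In the situation of Lemma \ref{blow}, $u_0=0$ and all $\alpha_i$ equal $1$.
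\end{lemma}

\begin{proof}
The sequence is bounded, and its weak limit $u_0$ is a critical point of $I$. By the profile decomposition of \cite{Ge}, along a subsequence,
\[
u_j=u_0+\sum_{i\le l}\tau_{ij}^{-\kappa}w_i\Big(\frac{\cdot-x_{ij}}{\tau_{ij}}\Big)+r_j^l,\qquad \lim_{l\to\infty}\limsup_{j\to\infty}\|r_j^l\|_q=0 .
\]
Here the parameters are pairwise asymptotically orthogonal, $w_i$ is the weak limit of the corresponding rescaling of $u_j$, and $\sum\|w_i\|^2<\infty$.

Consider a profile $w_i\ne0$. As $\Omega$ is bounded, $\tau_{ij}\to0$, and we may assume that $x_{ij}\to x_i\in\bar\Omega$ and $\tau_{ij}^{\kappa\e_j}\to\theta_i\in[0,1]$. The rescaled nonlinearities are bounded by $s_+^{q-1}$ and converge to $\theta_is_+^{q-1}$. So $-\Delta w_i=\theta_i(w_i)_+^{q-1}$, either in $\R^n$ or in a half-space with zero boundary values. Hence $\theta_i>0$ and $w_i>0$. There is no such solution of finite energy in a half-space \cite{EL}. So $w_i$ is $\alpha_i$ times a bubble, with $\theta_i\alpha_i^{q-2}=1$.

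In particular $\|w_i\|^2\ge S^{n/2}$. So there are finitely many profiles, and the remainder tends to $0$ in $L^q$. This gives the limit of $\nu(u_j)$, and also
\[
\int u_jg_{\e_j}(u_j)\to\int u_0^q+S^{n/2}\sum_i\theta_i\alpha_i^q=nI(u_0)+n\beta\sum_i\alpha_i^2 .
\]
The left side tends to $nc$, by \eqref{AR}. In the situation of Lemma \ref{blow}, $\int u_jg_{\e_j}(u_j)-\int u_j^q\to0$. Then $\sum\alpha_i^2=\sum\alpha_i^q$, so all $\alpha_i=1$.
\end{proof}

\noindent{\bf The cohomology of the parameter space.}
Fix a field $\F$ and an integer $m$. Let $B$ be the space of unordered $m$-tuples of points $(a_i,t_i)$ of the cone $(X\times[0,1])/(X\times\{0\})$. Let $B_{-1}$ be the set where some $t_i=1$. For $0\le k\le m$, let $B_k$ be the union of $B_{-1}$ and the set where at most $k$ of the $t_i$ are nonzero.

Let $Z$ be obtained from $X\times[0,1]$ by collapsing $X\times\{0\}$ to a point $o$, and $X\times\{1\}$ to the base point $*$. Let $Y=Z/\{o,*\}$. Let $Q_k=(X\times[0,1])^k/\Sym_k$, where $\Sym_k$ is the symmetric group, and let $\partial Q_k$ be the set where some $t_i\in\{0,1\}$. Then
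\[
B_k/B_{-1}=Z^{\wedge k}/\Sym_k,\qquad B_k/B_{k-1}=Y^{\wedge k}/\Sym_k=Q_k/\partial Q_k .
\]
Barycenter spaces are described in a similar way in \cite{KK}.

We order the vertices of $X$, regard all these spaces as simplicial sets, and use normalized chains and cochains. A cochain on a quotient by $\Sym_k$ is then the same thing as an invariant cochain. So the transfer $\tr a=\sum_{g\in\Sym_k}g^*a$ is a cochain map to the quotient. Let $\omega\mapsto\omega'$ be the isomorphism $H^d(X)\to\tilde H^{d+1}(Y)$ given by the product with a generator of $H^1([0,1],\{0,1\})$. Define
\[
\langle\omega_1,\dots,\omega_k\rangle=\tr(\omega_1'\times\dots\times\omega_k')\in H^*(B_k,B_{k-1}).
\]
Let $A_k$ be the span of these classes, with $A_0=H^0(B_0,B_{-1})=\F$.

For $\omega\in H^{>0}(X)$, the invariant cocycle $\sum_i\mathrm{pr}_i^*\omega$ defines a class $\hat\omega$ on $X^k/\Sym_k$. It acts on $H^*(Q_k,\partial Q_k)=H^*(B_k,B_{k-1})$ by cup product.

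Finally let $R=\bigoplus_kR_k$, where $R_k$ is the space of coinvariants of $\Sym_k$ in $H^{\ge2}(Y)^{\otimes k}$, with the usual signs. If $\F=\Z_2$, then $R$ is a polynomial algebra in $b_\F(\Omega)$ variables. In characteristic different from $2$, it is polynomial on the generators of even degree and exterior on those of odd degree.

\begin{lemma}\label{alg}~\\
a) The coboundary $\partial^*:H^*(B_k,B_{k-1})\to H^{*+1}(B_{k+1},B_k)$ satisfies $\partial^*\langle\omega_1,\dots,\omega_k\rangle=\langle1,\omega_1,\dots,\omega_k\rangle$.\\
b) $\hat\omega\cup\langle\omega_1,\dots,\omega_k\rangle=\sum_i\pm\langle\omega_1,\dots,\omega\cup\omega_i,\dots,\omega_k\rangle$, with the sign $+$ for $i=1$.\\
c) There is a linear map $\pi:A_k\to R_k$ which sends $\langle\omega_1,\dots,\omega_k\rangle$ to $\omega_1'\cdots\omega_k'$ if all $\omega_i$ have positive degree, and to $0$ if some $\omega_i=1$. Consequently
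\begin{equation}\label{mult}
\pi(\hat\omega\cup\partial^*a)=\omega'\,\pi(a)\qquad\text{for }a\in A_k,\ \omega\in H^{>0}(X).
\end{equation}
\end{lemma}

\begin{proof}
a) Let $\chi$ be the $0$-cochain on $Z$ with $\chi(o)=1$ and $\chi(*)=0$. We choose the generator of $H^1([0,1],\{0,1\})$ so that the coboundary of $\chi$ represents $1'$. Let $e_i$ be a cocycle representing $\omega_i'$. Evaluate $\tr(\chi\times e_1\times\dots\times e_k)$ on a simplex $(o,z_1,\dots,z_k)$. A permutation which puts the entry $o$ in the slot of some $e_i$ contributes $0$. The other permutations give $\tr(e_1\times\dots\times e_k)$. So we have extended this cocycle from $B_k$ to $B_{k+1}$, and the coboundary of the extension represents $\langle1,\omega_1,\dots,\omega_k\rangle$.

b) The transfer commutes with the cup product by an invariant cochain.

c) The dual of $R_k$ is the space of invariant tensors $t\in H_{\ge2}(Y)^{\otimes k}$. So it is enough to find, for each such $t$, a cycle $\bar c$ of $Y^{\wedge k}/\Sym_k$ with $(\tr a)(\bar c)=a(t)$ for all $a\in\tilde H^*(Y^{\wedge k})$. We use the classical construction of divided powers.

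Represent homology classes by cycles in a linear way, and apply the shuffle map, which is equivariant. This gives an invariant cycle $c$ of $Y^{\wedge k}$ representing $t$. Its simplices have the form $(\theta_1^*y_1,\dots,\theta_k^*y_k)$. Here each $y_i$ is nondegenerate of dimension at least $2$, the $\theta_i$ are monotone surjections, and exactly one $\theta_i$ increases at each step $l\to l+1$.

We claim that these simplices and their faces of codimension one have trivial stabilizer, unless they lie at the base point. Suppose that two coordinates $i\ne j$ of such a simplex or face equal the same $z$. Then $z$ is degenerate at every step where $\theta_i$ or $\theta_j$ is constant. If this covers all steps, $z$ is a degeneracy of the only vertex of $Y$, and we are at the base point. Otherwise we have a face which merges a step of $\theta_i$ with a step of $\theta_j$, and $z$ is degenerate at all other steps. But $\theta_i$ is still onto on this face, so $z$ is nondegenerate at $\dim y_i\ge2$ steps. This contradiction proves the claim.

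Thus $c=\sum_gg\,c_1$ for a chain $c_1$ such that $\partial c_1$ lies in a free $\F[\Sym_k]$-module. In a free module, the kernel of $\sum_gg$ is the kernel of the projection to the coinvariants. So the image $\bar c$ of $c_1$ is a cycle, and $(\tr a)(\bar c)=a(c)$.

Formula \eqref{mult} follows from a) and b), since all terms but the first keep the entry $1$.
\end{proof}

\section{Multiplicity of solutions}

We fix $m\ge m_0$ and compare the filtration $(B_k)$ with the sublevel sets of $I_\e$. The parameters $r,\eta,\tau,\e$ are chosen in this order.

\medskip\noindent{\bf Choice of $r$.}
The set $\Sigma_k\cong\bar\Omega^k/\Sym_k$ is a compact polyhedron, hence a neighborhood retract in $E$. For $u\in\mathcal S$, the measures $\mu\ge\nu(u)$ form a closed set disjoint from $\Sigma_k$. We fix $0<r<\frac q2-1$ so that, for $1\le k\le m$, these closed sets are at distance more than $r$ from $\Sigma_k$, and the $r$-neighborhood of $\Sigma_k$ has a retraction $\mathcal R$ onto $\Sigma_k$.

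\begin{lemma}\label{gap}
There is $\sigma>0$ such that $\|I_\e'(u)\|\ge\sigma$ whenever $\e\le\sigma$, $|I_\e(u)-k\beta|\le\sigma$ and $r/4\le d_k(u)\le r$ for some $1\le k\le m$.
\end{lemma}

\begin{proof}
Otherwise Lemma \ref{PS} applies to a sequence with $c=k\beta$ and $r/4\le d_k(u_j)\le r$. The choice of $r$ gives $u_0=0$. Then $\sum\alpha_i^2=k$ and $\sum\alpha_i^q\le k+r$. Since $\alpha^q-\alpha^2\ge(\frac q2-1)(\alpha^2-1)$, we obtain $0\le(\frac q2-1)(k-l)\le r$. So $l=k$ and all $\alpha_i=1$. Hence $d_k(u_j)\to0$, a contradiction.
\end{proof}

\noindent{\bf Choice of $\eta$, $\tau$ and $\e$.}
Let $\Lambda$ bound the derivative of $\nu:H\to E$ on the sets $\{d_k\le r\}$, $k\le m$. Take
\[
0<\eta<\min\Big(\sigma,\frac\beta4,\frac{r\sigma}{8\Lambda}\Big)
\]
so small that Lemma \ref{test} b) applies for $k\le m$, and that no $u\in\mathcal S$ satisfies $0<|I(u)-k\beta|\le\eta$ for an integer $k$.

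Define $f:B\to H$ by \eqref{f} with $s_i=Ts_i'$, where $s_i'=t_i$ is the cone coordinate. For $T$ large and $\tau$ small, \eqref{one}, \eqref{sub} and Lemma \ref{test} a) give $\eta'\in(0,\eta)$ such that
\[
I\circ f<-\eta\text{ on }B_{-1},\qquad I\circ f<k\beta+\eta\text{ on }B_k\ (k\ge0),\qquad I\circ f<m\beta-\eta'\text{ on }B_m .
\]
Set
\[
W_{-1}=\{I_\e<-\eta\},\quad W_k=\{I_\e<k\beta+\eta\}\ \ (0\le k<m),\quad W_m=\{I_\e<m\beta-\eta'\}.
\]
We fix $\e$ so small that the following two properties hold.
\begin{itemize}
\item[(i)] $I_\e\le I+\eta$ on $f(B)$, and $f(B_k)\subset W_k$ for all $k$.
\item[(ii)] Every critical point $u\notin\mathcal S\cup\{0\}$ of $I_\e$ with $I_\e(u)\le m\beta$ satisfies $|I_\e(u)-k\beta|<\eta'$ and $d_k(u)<r/2$ for some $1\le k\le m$.
\end{itemize}
Property (i) holds because $B$ is compact and $f(B)$ is bounded in $L^\infty$. For (ii), consider critical points $u_j$ of $I_{\e_j}$ with $\e_j\to0$. If they are bounded in $L^\infty$, a subsequence converges uniformly to an element of $\mathcal S\cup\{0\}$. Then $u_j<L$, and so $u_j\in\mathcal S\cup\{0\}$. If they are unbounded, Lemmas \ref{blow} and \ref{PS} apply, and $l\ge1$ because $\|u_j\|^2\ge S^{n/2}$.

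\medskip
We use the flow $\dot u=-\nabla I_\e(u)/(1+\|\nabla I_\e(u)\|)$. For $1\le k<m$, let $F_k$ be the set of $u\in W_k$ with $d_k(u)<r/2$ whose forward trajectory stays in $\{I_\e\ge k\beta-\eta\}$. Put $F_m=\emptyset$ and $W_k'=W_k\setminus F_k$, so that $W_{k-1}\subset W_k'$. Let
\[
N_k^d=\sum_{\substack{u\in\mathcal S\\ k\beta<I(u)\le(k+1)\beta}}\dim C^d(u;\F),\qquad N_k=\sum_dN_k^d .
\]
Note that $N_0=0$.

\begin{lemma}\label{morse}
For $1\le k\le m$, $F_k$ is closed in $W_k$, and $\dim H^d(W_k',W_{k-1})\le N_{k-1}^d$.
\end{lemma}

\begin{proof}
Let $k<m$. Consider a trajectory in $W_k$ which stays in $\{I_\e\ge k\beta-\eta\}$. As long as $r/4\le d_k\le r$, Lemma \ref{gap} gives
\[
\Big|\frac d{dt}d_k\Big|\le\Lambda\|\dot u\|\le-\frac\Lambda\sigma\frac d{dt}I_\e .
\]
The total decrease of $I_\e$ is at most $2\eta$. So if $d_k=r/2$ at some time, then $|d_k-r/2|<r/4$ at all later times. By Lemma \ref{gap} again, $I_\e\to-\infty$, which is absurd. Thus $d_k\ne r/2$ along such a trajectory. It follows that $F_k$ is closed in $W_k$, and that $W_k'$ is open and positively invariant. For $k=m$ these facts are obvious.

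Now take a trajectory in $W_k'$ which never enters $W_{k-1}$. By the Palais--Smale condition it has a critical cluster point. If this point were not in $\mathcal S$, then (ii) would give $k<m$ and the trajectory would meet $F_k$. So the cluster point is in $\mathcal S$. It is an isolated critical point, hence the trajectory converges to it. It lies in $W_k'$, since $d_k>r$ on $\mathcal S$.

The usual proof of the Morse inequalities \cite[Chapter I]{Ch} only moves points along trajectories and to their limits. It therefore applies in $W_k'$. The critical points in $W_k'\setminus W_{k-1}$ are solutions with $(k-1)\beta<I\le k\beta$, and their critical groups for $I_\e$ and $I$ agree.
\end{proof}

For $1\le k\le m$ define the graded subspace
\[
V_k=A_k\cap\operatorname{Im}\big(f^*:H^*(W_k,W_k')\to H^*(B_k,B_{k-1})\big),
\]
and put $V_0=A_0$. Then $V_m=0$, because $W_m'=W_m$.

Every element of $V_k$ comes from $H^*(W_k,W_{k-1})$. For $k\ge1$ this is clear. For $k=0$, observe that $I_\e\ge0$ on the ball $\|u\|\le S^{n/4}$, and $I_\e\ge\beta$ on its boundary. So the indicator function of this ball defines a class in $H^0(W_0,W_{-1})$, whose image generates $A_0$.

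\begin{lemma}\label{module}
We have $\hat\omega\cup V_k\subset V_k$ for all $\omega\in H^{>0}(X)$ and $1\le k\le m$.
\end{lemma}

\begin{proof}
We may assume $k<m$. By Lemma \ref{alg} b), $A_k$ is stable under $\hat\omega$, so it is enough to treat the image of $f^*$. View $f$ as a map on $Q_k$, and set
\[
\mathcal O=W_k\cap\{d_k<r/2\},\qquad K=f^{-1}(F_k),\qquad \mathcal N=\{I\circ f>k\beta-3\eta\}.
\]
The set $K$ is closed and disjoint from $\partial Q_k$. By (i), $\mathcal N$ is an open neighborhood of $K$. By Lemma \ref{test} b), $f(\mathcal N)\subset\mathcal O$. By excision, $f^*$ is the composition
\begin{multline*}
H^*(W_k,W_k')\cong H^*(\mathcal O,\mathcal O\setminus F_k)\to H^*(\mathcal N,\mathcal N\setminus K)\\
\cong H^*(Q_k,Q_k\setminus K)\to H^*(Q_k,\partial Q_k).
\end{multline*}
The inclusion $X^k/\Sym_k\to\Sigma_k$ is a homotopy equivalence, so $\hat\omega$ may be viewed as a class on $\Sigma_k$. Let $\Theta=\mathcal R\circ\nu:\mathcal O\to\Sigma_k$. On $\mathcal N$, the segment from $\nu(f)$ to $\sum\delta_{a_i}$ stays within distance $r/2$ of $\Sigma_k$. Hence $\Theta\circ f$ is homotopic on $\mathcal N$ to the projection $Q_k\to X^k/\Sym_k$. Therefore $\hat\omega\cup f^*\xi=f^*(\Theta^*\hat\omega\cup\xi)$ for every $\xi\in H^*(\mathcal O,\mathcal O\setminus F_k)$.
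\end{proof}

\noindent{\bf End of the proof of Theorem \ref{T1}.}
Let $0\le k<m$. Choose a linear map $a\mapsto\xi_a$ from $V_k$ to $H^*(W_k,W_{k-1})$ which preserves degrees and satisfies $f^*\xi_a=a$. Let $V_k'$ be the set of $a\in V_k$ such that the coboundary $\partial^*\xi_a\in H^{*+1}(W_{k+1},W_k)$ restricts to zero in $H^{*+1}(W_{k+1}',W_k)$. By Lemma \ref{morse}, in each degree $d$ the codimension of $V_k'$ in $V_k$ is at most $N_k^{d+1}$.

Let $a\in V_k'$. By the exact sequence of the triple $(W_{k+1},W_{k+1}',W_k)$, the class $\partial^*\xi_a$ comes from $H^*(W_{k+1},W_{k+1}')$. Together with Lemma \ref{alg} a), this gives $\partial^*a=f^*\partial^*\xi_a\in V_{k+1}$. Put $P_k=\pi(V_k)\subset R_k$. Lemma \ref{module} and \eqref{mult} yield
\begin{equation}\label{step}
\omega'\,\pi(V_k')\subset P_{k+1}\qquad\text{for all }\omega\in H^{>0}(X).
\end{equation}
Since $N_0=0$, we obtain $P_1=R_1$, which has dimension $b_\F(\Omega)$. On the other hand $P_m=0$.

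1) We may assume $b(\Omega)>0$. Choose $\F$ with $b_\F(\Omega)=b(\Omega)$. If $H^*(\Omega;\F)$ vanishes in odd degrees, then $1+b_\F(\Omega)$ is the Euler characteristic of $\Omega$, which is at most $1+b_{\Z_2}(\Omega)$. In that case we replace $\F$ by $\Z_2$. So either $\F=\Z_2$, or there is a nonzero class of odd degree. In both cases there is a homogeneous $\omega$ such that $\omega'$ is not a zero divisor in $R$. By \eqref{step},
\[
\dim P_{k+1}\ge\dim\pi(V_k')\ge\dim P_k-N_k .
\]
Summing over $1\le k<m$ gives $N(\Omega)\ge\sum_kN_k\ge b(\Omega)$.

2) Take $\F=\Z_2$, and repeat this count for the part of $P_k$ of degree at least $d+1$. For $k=1$ its dimension is $\sum_{j\ge d}\dim H^j(\Omega;\Z_2)$. Multiplication by $\omega'$ raises degrees, so the loss at step $k$ is at most $\sum_{j\ge d+2}N_k^j$. For nondegenerate solutions, $N_k^j$ counts those of Morse index $j$.

3) Take $\F=\Z_2$ and $m>k$. Here $N_0=\dots=N_{k-1}=0$, so \eqref{step} gives $P_k=R_k$. This space has dimension $\binom{b_{\Z_2}(\Omega)+k-1}{k}$, and we conclude as in 1). \hfill$\Box$

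\medskip\noindent{\bf Proof of Corollary \ref{C}.}
We recall the transversality argument of \cite{ST}. Pull the functional of $(\mathrm{Id}+\psi)(\Omega)$ back to $H$. Its gradient is a $C^1$ function of $(\psi,u)$, and is Fredholm of index $0$ in $u$. At a solution $u$, an element $w$ of the cokernel of the full derivative solves the linearized Dirichlet problem. By Hadamard's formula it also satisfies $\partial_\nn u\,\partial_\nn w=0$ on the boundary, where $\nn$ is the normal. Hopf's lemma and unique continuation give $w=0$. By the Sard--Smale theorem, all solutions are nondegenerate for a residual set of $\psi$. Theorem \ref{T1} then gives $b(\Omega)$ distinct solutions.

By the implicit function theorem in $H$, they continue to distinct nonzero solutions of $-\dv(p\nabla u)=u_+^{q-1}+\lambda u$ for $(p,\lambda)$ near $(1,0)$ in $L^\infty\times\R$. These are positive by the maximum principle. \hfill$\Box$

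\section{Domains with the least number of solutions}

We prove Theorem \ref{T2} with the exterior domains
\[
D_\e=\R^n\setminus\bigcup_{i=0}^b\bar B(a_i,\e r_i),
\]
where $\e$ now measures the size of the holes. An inversion centered at $a_0$ maps $D_\e\cup\{\infty\}$ onto a ball $\Omega$ with $b$ spherical holes, and $b(\Omega)=b$. Problem \eqref{P} is conformally invariant. So we work on the sphere $\R^n\cup\{\infty\}$, and statements near $\infty$ refer to Kelvin transforms. By Theorem \ref{T1}, it is enough to show that for small $\e$ there are at most $b$ solutions, all nondegenerate.

The centers and radii are chosen by means of the function
\[
\Phi(\xi,\tau)=\sum_{i=0}^b\varphi_i,\qquad\varphi_i=\Big(\frac{r_i\tau}{\tau^2+|\xi-a_i|^2}\Big)^{n-2},
\]
which is a constant multiple of $\sum_ir_i^{n-2}U_{\xi,\tau}(a_i)^2$.

\begin{lemma}\label{Phi}
There are distinct points $a_i$ and numbers $r_i>0$ such that $\Phi$ has exactly $b$ critical points in $\R^n\times(0,\infty)$, all nondegenerate.
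\end{lemma}

\begin{proof}
We have $\tau\nabla\varphi_i=(n-2)\varphi_ie_i$, with the unit vector
\[
e_i=\frac{\big(2\tau(a_i-\xi),\,|\xi-a_i|^2-\tau^2\big)}{\tau^2+|\xi-a_i|^2}.
\]
This settles the case $b=0$. For the inductive step, add a new point $a_b$ and let $r_b\to0$. In a large fixed compact set there are exactly $b-1$ critical points, all nondegenerate.

Consider critical points which leave every compact set. They satisfy $\sum\varphi_ie_i=0$. If $|\xi|+\tau\to\infty$, all the $e_i$ become equal, which is impossible. So we may assume $(\xi,\tau)\to(\bar x,0)$. Then $e_i\to(0,1)$ whenever $a_i\ne\bar x$. Hence $\bar x=a_l$ for some $l$, $e_l\to(0,-1)$, and $\varphi_l\sim\sum_{i\ne l}\varphi_i$. If $l<b$, then $\varphi_l/\varphi_i\to\infty$ for all $i\ne l$, a contradiction. So $l=b$, $|\xi-a_b|=o(\tau)$, and $\tau$ is comparable to $\sqrt{r_b}$.

Write $(\xi,\tau)=(a_b,0)+\sqrt{r_b}\,(\zeta,t)$. Then $r_b^{-\kappa}\Phi$ converges in $C^2_{loc}$ to $At^{n-2}+\big(\frac t{t^2+|\zeta|^2}\big)^{n-2}$, with $A>0$. This function has exactly one critical point, and it is nondegenerate.
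\end{proof}

For a conformal vector field $\mathcal X$, put $\mathcal L_{\mathcal X}v=\mathcal X\cdot\nabla v+\frac\kappa n(\dv\mathcal X)v$ and
\[
J^i_{\mathcal X}(v,w)=\int_{\partial B(a_i,\e r_i)}\partial_\nn v\,\partial_\nn w\ \mathcal X\cdot\nn,\qquad J_{\mathcal X}=\sum_iJ^i_{\mathcal X},
\]
where $\nn$ points away from $a_i$. If $u$ is a solution and $w$ solves the linearized Dirichlet problem, then
\begin{equation}\label{poh}
J_{\mathcal X}(u,u)=0,\qquad J_{\mathcal X}(u,w)=0 .
\end{equation}
The first identity is Pohozaev's. The second is Green's formula for $w$ and $\mathcal L_{\mathcal X}u$. The use of such identities to prove local uniqueness is well known; see \cite{CLP}.

\begin{lemma}\label{flux}
Let $\e_j\to0$. Let $v_j$ vanish on $\partial B(a_i,\e_jr_i)$ and satisfy $|\Delta v_j|\le C|v_j|$ in the part of $D_{\e_j}$ near $a_i$. Suppose that $v_j\to v$ locally uniformly in a punctured neighborhood of $a_i$. Let $w_j\to w$ have the same properties. Then $v$ and $w$ are $C^1$ at $a_i$, and
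\[
\e_j^{2-n}J^i_{\mathcal X}(v_j,w_j)\to(n-2)|S^{n-1}|\,r_i^{n-2}\,(v\mathcal L_{\mathcal X}w+w\mathcal L_{\mathcal X}v)(a_i).
\]
\end{lemma}

\begin{proof}
Let $\rho=\e_jr_i$. By the maximum principle, $v_j$ is bounded in a small fixed ball around $a_i$. Extend $\Delta v_j$ by zero into the hole. Let $\tilde v_j$ have this Laplacian in the ball and agree with $v_j$ on its boundary. Then $\tilde v_j\to v$ in $C^{1,1/2}$ near $a_i$.

The difference $\tilde v_j-v_j$ is harmonic in the annulus and vanishes on the outer sphere. On the inner sphere it equals $\tilde v_j(a_i)+\nabla\tilde v_j(a_i)\cdot(x-a_i)$, up to an error whose $C^{1,1/2}$ norm is $O(\rho^{3/2})$ after rescaling to the unit sphere. Solving explicitly for the affine data, we get
\[
\partial_\nn v_j=\frac{(n-2)\gamma_j}\rho+n\nabla v(a_i)\cdot\nn+o(1),
\]
with constants $\gamma_j\to v(a_i)$. The same holds for $w_j$. Moreover $\mathcal X\cdot\nn=\mathcal X(a_i)\cdot\nn+\frac\rho n\dv\mathcal X(a_i)+O(\rho^2)$. We multiply these three expansions and integrate.
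\end{proof}

To exclude blow-up we use Schoen's local estimates (see \cite{LZ}). A positive solution of $-\Delta u=u^{q-1}$ in $B(x,3R)$ satisfies
\begin{equation}\label{schoen}
\max_{\bar B(x,R)}u\ \min_{\bar B(x,2R)}u\le C(n)R^{2-n},\qquad\int_{B(x,R)}u^q\le C(n).
\end{equation}
Let $O$ be the complement of a finite set in the sphere. Let $u_j$ be positive solutions, defined on each compact subset of $O$ for large $j$. By \eqref{schoen} and small-energy regularity, a subsequence is locally bounded outside a set $\Gamma$ which is locally finite in $O$. A fixed amount of $\int u_j^q$ concentrates at each point of $\Gamma$. Let $c_j$ be the value of $u_j$ at a fixed point of $O\setminus\Gamma$. By Harnack's inequality we may assume that $c_j$ converges and that $u_j/c_j\to h>0$ in $C^1_{loc}(O\setminus\Gamma)$.

\begin{lemma}\label{pole}
Assume one of the following.\\
a) $\bar x\in\Gamma$.\\
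b) $\bar x\in\R^n\setminus O$; $u_j$ is a solution in $B(\bar x,R)\setminus\bar B(\bar x,\rho_j)$ which vanishes on the inner sphere; $\rho_j\to0$; and $u_j(x_j)\to\infty$ for some $x_j\to\bar x$.\\
Then $c_j\to0$ and $h=\gamma|x-\bar x|^{2-n}$ with $\gamma>0$. If $\bar x=\infty$, this means that $h$ is constant.
\end{lemma}

\begin{proof}
We may take $\bar x=0$. Put $w_j(t,\theta)=e^{\kappa t}u_j(e^t\theta)$, and let $\bar w_j(t)$ be its mean over $\theta\in S^{n-1}$. The quantity
\[
\mathcal P_j=\int_{S^{n-1}}\Big((\partial_tw_j)^2-|\nabla_\theta w_j|^2-\kappa^2w_j^2+\frac2qw_j^q\Big)d\theta
\]
does not depend on $t$. It is nonnegative, as one sees by letting $t\to-\infty$ in case a) and by taking $t=\log\rho_j$ in case b).

It is enough to show that $c_j\to0$ and that $h$ is unbounded at $0$. Indeed, then $h=\gamma|x|^{2-n}+h_0$ with $\gamma>0$. The function $h_0$ is harmonic near $0$, and it extends to a nonnegative superharmonic function on $\R^n$. Since $\mathcal P_j/c_j^2\to-4\kappa^2|S^{n-1}|\gamma h_0(0)$, we get $h_0(0)\le0$, and so $h_0\equiv0$.

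a) By \eqref{schoen}, $c_j\max_{\bar B(0,R)}u_j\le C$ for a small fixed $R$. So $c_j\to0$, and
\[
\int_{B(0,R)}u_j^{q-1}\ge\frac{c_j}C\int_{B(0,R)}u_j^q\ge c\,c_j .
\]
Thus $h$ has nonzero flux around $0$. This proves a), and shows that $\Gamma$ has at most one point.

b) By \cite{CGS}, a positive solution with a nonremovable isolated singularity is asymptotic to a singular radial solution, and for these $\mathcal P<0$. So $\lim u_j$ is bounded near $0$, and
\begin{equation}\label{small}
\lim_{t\to-\infty}\lim_{j\to\infty}\max_\theta w_j(t,\theta)=0 .
\end{equation}

There are $\eta,K>0$ such that $\bar w_j'(t)\ne0$ whenever $w_j$ is defined and at most $\eta$ on $[t-K,t+K]\times S^{n-1}$. Otherwise, by Harnack's inequality, normalized translates would converge to a positive solution of the linear equation on the whole cylinder, whose mean is critical at $0$. This limit is $\cosh\kappa t$, which contradicts $\mathcal P_j\ge0$. We may assume $\eta^{q-2}<\frac29$. By \eqref{small}, we fix $t_0$ with $\lim_jw_j\le\eta/2$ for $t\le t_0$.

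Suppose that $w_j\le\eta$ for all $t\le t_0$, along a subsequence. Then $-\Delta u_j\le\eta^{q-2}|x|^{-2}u_j$, and comparison gives $u_j\le C|x|^{-1/3}$. Since $q-1\le5$, the Newtonian potential of $u_j^{q-1}$ is bounded. So $u_j$ is bounded near $0$, contrary to the hypothesis. Hence there is a largest $t_j<t_0$ with $\max_\theta w_j(t_j,\theta)=\eta$, and $t_j\to-\infty$. The function $\bar w_j$ is monotone on $[t_j+K,t_0-K]$. We show that it decreases.

The method of moving planes in the variable $t$, started from the hole, gives $\partial_tw_j>0$ for $t<\frac12\log(\rho_jR)$. So $t_j\ge\frac12\log(\rho_jR)$. Hence the solutions $e^{\kappa t_j}u_j(e^{t_j}x)$ are defined on sets which exhaust $\R^n\setminus\{0\}$. If they are locally bounded, they converge to a positive solution. Then $\bar w_j(t_j+K)\ge c>0$, and $\bar w_j$ decreases by \eqref{small}. If they are not, part a) applies to them. Then a multiple of $\bar w_j(t_j+t)$ converges to $e^{-\kappa t}$ for large $t$, and again $\bar w_j$ decreases.

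It follows that $s^\kappa$ times the mean of $h$ on $|x|=s$ is nonincreasing for small $s$. So $h$ is unbounded at $0$. Since $\lim u_j$ is bounded, $c_j\to0$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T2}.}
Take $a_i$ and $r_i$ from Lemma \ref{Phi}. Let $\e_j\to0$, and let $u_j$ be a solution in $D_{\e_j}$. We pass to subsequences freely.

{\it Step 1: $u_j$ is bounded on the sphere.} Suppose not. By Lemma \ref{pole}, there is exactly one blow-up point $\bar x$, and $u_j/c_j\to h$ with $h$ as in that lemma. Lemma \ref{flux} applies to $u_j/c_j$ at every $a_i\ne\bar x$. Take $\mathcal X=x-\bar x$, or $\mathcal X=x$ if $\bar x=\infty$. Then $\mathcal L_{\mathcal X}h=-\kappa h$ or $\mathcal L_{\mathcal X}h=\kappa h$, respectively.

If $\bar x$ is none of the $a_i$, then $c_j^{-2}\e_j^{2-n}J_{\mathcal X}(u_j,u_j)$ has a nonzero limit. This contradicts \eqref{poh}.

Let $\bar x=a_l$. For every $M$, we have $u_j\ge Mc_j$ on a small fixed sphere around $a_l$ when $j$ is large. By the maximum principle,
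\[
u_j\ge Mc_j\big(1-(\e_jr_l/|x-a_l|)^{n-2}\big)
\]
inside this sphere. Since $\mathcal X\cdot\nn=\e_jr_l$ on the hole, $J^l_{\mathcal X}(u_j,u_j)\ge cM^2c_j^2\e_j^{n-2}$. The other holes contribute $O(c_j^2\e_j^{n-2})$. For large $M$ this again contradicts \eqref{poh}.

{\it Step 2: the limit.} By Step 1, $u_j$ converges away from the $a_i$ to a bounded solution on the sphere. The limit is nonzero, because $\int u_j^q\ge S^{n/2}$. So it is a bubble $U=U_{\xi,\tau}$. By \eqref{poh} and Lemma \ref{flux},
\[
\sum_ir_i^{n-2}(U\mathcal L_{\mathcal X}U)(a_i)=0\quad\text{for all }\mathcal X.
\]
The functions $\mathcal L_{\mathcal X}U$ span the tangent space to the manifold of bubbles. So $(\xi,\tau)$ is one of the $b$ critical points of $\Phi$.

{\it Step 3: uniqueness and nondegeneracy.} Suppose that there are solutions $\tilde u_j\ne u_j$ with the same limit $U$, and let $z_j$ be a multiple of $u_j-\tilde u_j$. Or suppose that $u_j$ is degenerate; then put $\tilde u_j=u_j$ and let $z_j$ be in the kernel of the linearized problem. Normalize $z_j$ in $L^2$ of the sphere. In both cases \eqref{poh} gives $J_{\mathcal X}(u_j+\tilde u_j,z_j)=0$.

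The functions $z_j$ solve linear equations with bounded potentials, so they are bounded in $H^1$ of the sphere. They converge to a nonzero solution $z$ of $-\Delta z=(q-1)U^{q-2}z$ on the whole sphere. Such solutions correspond to first spherical harmonics, so $z$ is tangent to the manifold of bubbles. Lemma \ref{flux} gives
\[
\sum_ir_i^{n-2}(z\mathcal L_{\mathcal X}U+U\mathcal L_{\mathcal X}z)(a_i)=0\quad\text{for all }\mathcal X .
\]
The left side is the derivative, in the direction $z$, of the expression in Step 2. So $z$ lies in the kernel of the Hessian of $\Phi$, which contradicts Lemma \ref{Phi}.

Thus for small $\e$ there are at most $b$ solutions, all nondegenerate. By Theorem \ref{T1} there are exactly $b$. \hfill$\Box$

\end{document}
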